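# Generic mean curvature flow in a closed manifold is eventually smooth and converges to stable minimal hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N$ be a closed Riemannian manifold of dimension between 3 and 7. Consider any foliation of an open subset of $N$ by a one-parameter family of closed hypersurfaces. We prove that the level set flow of all but countably many leaves is smooth, or empty, after a finite time. Each of its components then converges smoothly to a stable minimal hypersurface. The main tool is a curvature estimate for the regularized level set equation that is uniform in time.

## 1. Introduction

Throughout, $N^{n+1}$ is a closed smooth Riemannian manifold and $2\le n\le 6$. We make no assumption on the metric. A minimal hypersurface $\Sigma$ is called *stable* if
$$\int_\Sigma (|A|^2+\operatorname{Ric}(\nu,\nu))f^2\le\int_\Sigma|\nabla f|^2$$
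for all compactly supported functions $f$. For closed one-sided $\Sigma$ this says that the two-sided double cover is stable, which is stronger than the usual condition.

### Previous results

Building on Ilmanen's work, Sun [Su] and Bamler–Kleiner [BK], Mramor and Sun [MS] proved the following for $n=2$.

* An almost regular flow either becomes extinct or converges to a smooth minimal surface with multiplicity. The convergence is as varifolds, along a sequence of times.
* The limit is unique if it is strictly stable.
* The limit can be made stable if the flow is stopped and perturbed by hand finitely many times.

They point out that it is desirable to perturb only the initial surface, and that higher multiplicity is the obstruction.

Chen and Sun [CS] showed that a connected flow can converge with multiplicity two to a two-sided limit. They conjectured that a generic flow instead breaks into components, each converging with multiplicity one [CS, Conjecture 1.2].

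For $n\le6$, eventual smoothness and convergence to a stable limit were known for *mean convex* flows, by White [Wh1]. Without mean convexity, the finite-time theory of generic flows is well developed for surfaces [CCMS, BK, DHS]. In higher dimensions it requires additional hypotheses; see the introduction of [DHS].

### New results

**Theorem A.** *Let $M^n$ be a closed manifold, $I$ an open interval, and $\Phi:M\times I\to N$ a smooth embedding. Let $M^s_t$ be the level set flow of $\Phi(M\times\{s\})$. For all but countably many $s\in I$ there is $T<\infty$ such that:*

1. *For $t\ge T$, $M^s_t$ is a smooth mean curvature flow of closed, embedded, two-sided hypersurfaces, possibly empty.*
2. *As $t\to\infty$, each component of $M^s_t$ converges smoothly to a connected, closed, embedded, stable minimal hypersurface $\Sigma$. The convergence is one-sheeted if $\Sigma$ is two-sided, and two-sheeted if $\Sigma$ is one-sided.*

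By the maximum principle, the limits of different components are disjoint or equal.

Every closed two-sided hypersurface belongs to its family of parallel hypersurfaces. So the conclusion holds for a $C^\infty$-dense set of two-sided initial data. For generic data, Theorem A improves [MS] in four ways:

* Only the initial hypersurface is perturbed.
* The limit is unique, without strict stability or analyticity.
* Singularities stop after a finite time, and the convergence is smooth.
* The ambient dimension may be anything from 3 to 7.

Theorem A also proves the Chen–Sun conjecture in these dimensions, with "generic" understood as above. The exception for one-sided limits is necessary. If the double cover of a one-sided $\Sigma$ is strictly stable, an open set of initial data converges to $2\Sigma$.

Some leaves must be excluded, since a leaf can be an unstable minimal hypersurface or the example of [CS]. We prove nothing about the exceptional leaves. In particular, we do not settle the separate conjecture [CS, Conjecture 1.3] that unstable limits always have multiplicity one.

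The proof does not classify finite-time singularities. It uses the Evans–Spruck regularization
$$\partial_tu^\varepsilon=W\operatorname{div}(Du^\varepsilon/W),\qquad W=\sqrt{\varepsilon^2+|Du^\varepsilon|^2},\qquad u^\varepsilon(\cdot,0)=u_0.\tag{1.1}$$
The graphs $\Gamma^{\varepsilon,s}_t=\{y=(u^\varepsilon(\cdot,t)-s)/\varepsilon\}\subset N\times\mathbb R$ are smooth mean curvature flows.

**Theorem B.** *If $u_0$ is a Morse function on $N$, there is a constant $C$ such that the second fundamental form of $\Gamma^{\varepsilon,s}_t$ satisfies*
$$|A|\le C(1+W^{-1})\qquad\text{for all }\varepsilon\in(0,1]\text{ and all }t\ge0.$$

Sections 3–5 prove Theorem B. They also show that the region where $W$ is bounded below converges to stable minimal hypersurfaces. Section 6 uses neighbouring levels to separate the sheets of a given level. Section 7 completes the proof of Theorem A.

### Tools and credits

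We use standard varifold and current theory [Si], Brakke compactness [I2], Huisken's monotonicity formula [H2], and the following results.

**Level set flow** [ES1, I1, HW]. As $\varepsilon\to0$, $u^\varepsilon$ converges locally uniformly to a function $u$ whose level sets are the level set flows of those of $u_0$. Level set flow is a semigroup, and it agrees with the classical flow while the latter exists. The flow of a disjoint union of two compact sets is the disjoint union of their flows.

**Wickramasekera's theorem** [Wi]. Let $V$ be a stationary integral $d$-varifold in a Riemannian $(d+1)$-manifold, with stable regular part. Suppose $V$ has no *classical singularity*. This means a point near which $\operatorname{spt}V$ is a union of three or more $C^{1,\alpha}$ hypersurfaces-with-boundary meeting only along their common boundary. Then $\operatorname{sing}V$ is empty if $d\le6$ and discrete if $d=7$.

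**The Schoen–Simon estimate** [SS]. For $n\le6$, embedded stable minimal hypersurfaces with bounded area satisfy interior curvature bounds. In particular, a properly embedded one in $\mathbb R^{n+1}$ with Euclidean area growth is a union of hyperplanes.

**White's regularity theorem** [Wh2]. There is $\epsilon_0>0$ with the following property. If smooth flows converge to a Brakke flow whose Gaussian density at a point is less than $1+\epsilon_0$, then their curvatures and all derivatives are uniformly bounded near that point.

Several ideas are borrowed:

* The $L^1$ estimate for $H$ is due to Evans and Spruck [ES4].
* Taking the logarithm of a positive Jacobi field goes back to [FS].
* Excluding classical singularities by slicing follows Tonegawa–Wickramasekera [TW].
* Section 5 uses the tilt function of [SS, Be] and a Codazzi argument from [H1].
* The calibration in Section 6 is modelled on White's one-sided minimization [Wh1].

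## 2. Basic estimates

Fix a Morse function $u_0$. We write $D$ for ambient derivatives, $\nabla$ for derivatives along a hypersurface, and $\Box=\partial_t-\Delta$ along a flow. On $\Gamma^{\varepsilon,s}_t$ put
$$\varphi=1/W,\qquad q=|A|^2+\operatorname{Ric}(\nu,\nu).$$
The upward normal has vertical component $\nu_y=\varepsilon\varphi$. Since $\partial_y$ is parallel,
$$\Box\varphi=q\varphi .$$
The mean curvature is $H=\operatorname{div}(Du^\varepsilon/W)=\varphi\,\partial_tu^\varepsilon$.

**Lemma 2.1.** *There are constants $C_0,\Lambda$, independent of $\varepsilon\in(0,1]$, $s$ and $t$, such that:*

1. *$|\partial_tu^\varepsilon|\le C_0$, and hence $|H|\le C_0\varphi$. Also $W\le C_0e^{C_0t}$ and $|A|\le C_0e^{C_0t}\varphi$.*
2. *$\int_N|H|\le C_0$ and $\int_0^\infty\!\int_NH^2W\le C_0$.*
3. *$\Gamma^{\varepsilon,s}_t$ has area at most $\Lambda$ in each slab $N\times[a,a+1]$. For $t\ge1$ it has area at most $C_0r^{n+1}$ in each ball of radius $r$.*

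*Proof.* (1) At $t=0$ we have $|\partial_tu^\varepsilon|+|A|W\le C|D^2u_0|$. Apply the maximum principle to $\partial_tu^\varepsilon$, to $\varphi$, and to $|A|/\varphi$. For the last, use $\Box|A|\le q|A|+C(1+|A|)$.

(2) Initially $|H|\le C/|Du_0|$. This is integrable because $u_0$ is Morse. Next, $\partial_tH=\operatorname{div}(a\,D\partial_tu^\varepsilon)$, where
$$a=W^{-1}(\mathrm{Id}-W^{-2}Du^\varepsilon\otimes Du^\varepsilon)>0.$$
Multiply by increasing smooth approximations of $\operatorname{sgn}(\partial_tu^\varepsilon)=\operatorname{sgn}H$ and integrate by parts. This shows that $\int_N|H|$ is nonincreasing. The second bound follows from $\frac d{dt}\int_NW=-\int_NH^2W$.

(3) For each regular value $\sigma$, the divergence theorem gives $\int_{\{u^\varepsilon=\sigma\}}|Du^\varepsilon|/W\le\int_N|H|$. The area element of the graph is
$$\frac W\varepsilon\,d\mathrm{vol}_N=\Big(\frac{|Du^\varepsilon|^2}{\varepsilon W}+\frac\varepsilon W\Big)d\mathrm{vol}_N.\tag{2.1}$$
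By the coarea formula, the area in a unit slab is at most $\int_N|H|+\operatorname{vol}N$. The monotonicity formula over a time interval of length one then bounds the area ratios. ∎

## 3. The limit of the region where $\varphi$ is bounded

For each $i$, take a flow $\Gamma^{\varepsilon_i,s_i}_t$, $1\le t\le t_i$, where $t_i\to\infty$. We also allow the disjoint union of two such flows with the same $\varepsilon_i$. Translate $t_i$ to time $0$. Then either leave the flow unscaled ($\lambda_i=1$), or rescale it parabolically about some point by factors $\lambda_i\to\infty$. Call the result $M^i_t$.

We embed $N\times\mathbb R$ isometrically, as a product, in a Euclidean space. The ambient spaces then converge to $N\times\mathbb R$ or to $\mathbb R^{n+1}\times\mathbb R$.

Let $\varphi_i=Q_i\varphi/\lambda_i$, with constants $Q_i\ge1$. We call the sequence *admissible* if, in the rescaled quantities:

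* **(A1)** $|A|\le K_i+\varphi_i$ on the whole flow, with constants $K_i\to K<\infty$.
* **(A2)** For every $L$, $\displaystyle\int_{-L}^0\int_{M^i_t\cap B_L\cap\{\varphi_i\le L\}}(H^2+\nu_y^2)\to0$.

**Proposition 3.1.** *Given an admissible sequence, pass to a subsequence so that the area measures of $M^i_t\cap\{\varphi_i\le L\}$ converge to measures $\mu_{t,L}$ for all integers $t\le0$ and $L\ge1$. Then*
$$\mu=\lim_{t\to-\infty}\lim_{L\to\infty}\mu_{t,L}$$
*exists. It is the area measure, with positive integer multiplicities, of $S=\Sigma\times\mathbb R$. Here $\Sigma$ is a smooth properly embedded minimal hypersurface, possibly empty or disconnected. Moreover:*

**(a)** *For all real $t\le0$ and all $L$, every weak limit of the area measures of $M^i_t\cap\{\varphi_i\le L\}$ is at most $\mu$.*

**(b)** *Suppose $p_i\in M^i_{\tau_i}$, $p_i\to p$, and both $\tau_i$ and $\varphi_i(p_i,\tau_i)$ are bounded. Then $p\in S$, and the tangent planes at $p_i$ converge to $T_pS$.*

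**(c)** *For $\eta\in C^1_c$ and $0<\alpha\le1$,*
$$\int (q\eta^2-|\nabla\eta|^2)\,d\mu\le\kappa_\alpha\,\sup_{t\le0}\,\limsup_{i\to\infty}\int_{M^i_t\cap\{\varphi_i\le\alpha\}}\eta^2 .$$
*Here $\kappa_\alpha=(K+\alpha)^2+\sup|\operatorname{Ric}|$, with $\operatorname{Ric}$ taken in the limit space.*

**(d)** *If $|A|\le K_i+o(1)\varphi_i$, then $|A_\Sigma|\le K$.*

*Proof.* **Step 1: an integral inequality.** Let $\omega(x)=\exp(-\sqrt{1+|x|^2})$, so that $|D\omega|\le\omega$. Let $\eta$ satisfy $|\eta|+|D\eta|\le C\omega$. For a constant $b\ge0$ put $\ell=\log\varphi_i+bt$. Then
$$\Box\ell=|\nabla\ell|^2+q+b.$$

Let $\chi=\chi(\ell)$ be bounded, decreasing and $C^{1,1}$. Assume $\chi(+\infty)=0$ and $|\chi''|\le\theta|\chi'|$, where $\theta\le\frac14$. Then
$$\Box\chi\le-|\chi'|\big(q+b+(1-\theta)|\nabla\ell|^2\big).$$
Integrate against $\eta^2$, and use
$$2|\eta\nabla\eta\cdot\nabla\ell|\le(1-2\theta)\eta^2|\nabla\ell|^2+(1-2\theta)^{-1}|\nabla\eta|^2.$$
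With all integrals over $M^i_t$, we obtain
$$\frac d{dt}\int\eta^2\chi+\int|\chi'|\eta^2\big(q+b+\theta|\nabla\ell|^2\big)\le\frac1{1-2\theta}\int|\chi'||\nabla\eta|^2+e_i(t),\tag{3.1}$$
where $e_i=\int\chi\,(2|\eta||D\eta||H|-\eta^2H^2)_+$.

The error $e_i$ tends to $0$ in $L^1$ on bounded time intervals. On $B_L\cap\{\varphi_i\le L\}$ this follows from (A2). Elsewhere the integrand is at most $\chi|D\eta|^2$, whose integral is uniformly small when $L$ is large.

Put $b_0=2+\sup|\operatorname{Ric}_N|$. With $b=b_0$ and $\eta=\omega$, (3.1) gives
$$\frac d{dt}\int\omega^2\chi+\int|\chi'|\omega^2\big(|A|^2+\theta|\nabla\ell|^2\big)\le e_i(t).\tag{3.2}$$

**Step 2: the measure $\mu$.** Let $\mu_t=\lim_L\mu_{t,L}$. Apply (3.1) with $b=b_0$ and $\chi=(1+e^{\theta\ell-1/\theta})^{-1}$, for which $|\chi'|\le\theta$. For an integer $t\le0$ and any $t'\in[t,0]$, this gives
$$\limsup_i\int_{M^i_{t'}}\eta^2\chi\le\mu_t(\eta^2)+C\theta|t|.$$
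Let $\theta\to0$. Then $\chi\to1$ uniformly on sets where $\ell$ is bounded above. Hence $\mu_t$ increases to a limit $\mu$ as $t\to-\infty$, and (a) holds.

Fix $\delta\in(0,\frac14)$. Choose integers $t_0,L_0$ with $\mu_{t_0,L_0}(\omega^2)\ge\mu(\omega^2)-\delta$. Apply (3.2) on $[t,t_0]$ with $\chi=(1+e^{(\ell-a)/4})^{-1}$ and $a$ large. This gives $L_1$, independent of $t$, such that
$$\liminf_i\int_{M^i_t\cap\{\log\varphi_i\le L_1+b_0|t|\}}\omega^2\ge\mu(\omega^2)-3\delta\qquad\text{for all }t\le t_0.\tag{3.3}$$

**Step 3: averaging in time.** For large $T$, put $L=L_1+b_0(|t_0|+T)$. Write $\langle\cdot\rangle$ for the time average over $[t_0-T,t_0]$. We use (3.1) with $b=0$, $\theta=\delta$ and
$$-\chi'(\ell)=\exp\big(-\delta\operatorname{dist}(\ell,[\log\alpha,L])\big).$$
Here $\sup\chi=L-\log\alpha+2/\delta$, and $\chi\ge L-\log L_0$ on $\{\varphi_i\le L_0\}$. By (a) and the choice of $t_0$,
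$$\limsup_i\Big(\int_{M^i_{t_0-T}}\eta^2\chi-\int_{M^i_{t_0}}\eta^2\chi\Big)\le\Big(\log\frac{L_0}\alpha+\frac2\delta\Big)\mu(\eta^2)+C\delta L.$$
For large $T$, the right side is at most $C\delta T$.

Let $\beta=e^{-\delta(\ell-L)_+}$. Then $\beta\ge|\chi'|$, with equality where $\varphi_i\ge\alpha$. Where $\varphi_i\le\alpha$, (A1) gives $q\le\kappa_\alpha+o(1)$. So for large $i$,
$$\Big\langle\int\eta^2\big(\beta q+\delta^{-1}|\nabla\beta|^2\big)\Big\rangle\le\frac1{1-2\delta}\Big\langle\int\beta|\nabla\eta|^2\Big\rangle+\kappa_\alpha\Big\langle\int_{\{\varphi_i\le\alpha\}}\eta^2\Big\rangle+C\delta.\tag{3.4}$$

Now let $\delta\to0$, choosing first $T$ and then $i$ sufficiently large for each $\delta$. By (a) and (3.3), the measures $\beta\,d\mathcal H^{n+1}$ and $1_{\{\ell\le L\}}d\mathcal H^{n+1}$ on $M^i_t$ both approach $\mu$. More precisely, the time averages of their distances to $\mu$, in a bounded metric for weak convergence, tend to $0$. Also, (3.4) with $\eta=\omega$ gives
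$$\Big\langle\int\omega^2\beta|A|^2\Big\rangle\le C,\qquad\Big\langle\int\omega^2|\nabla\beta|^2\Big\rangle\to0.$$

By Chebyshev's inequality, the coarea formula and (A2), we can choose one time slice and a level $c_i\in(\frac12,1)$ as follows. The area measures of the domains $F_i=\{\beta>c_i\}$ in these slices converge to $\mu$, and on every bounded set
$$\int_{F_i}|A|^2\le C,\qquad\mathcal H^n(\partial F_i)\to0,\qquad\int_{F_i}(H^2+\nu_y^2)\to0.\tag{3.5}$$
By Allard's compactness theorem, $F_i$ converges to a stationary integral varifold $V$ with weight $\mu$. The field $\partial_y$ is tangent to $V$ almost everywhere, so stationarity gives $V=V_0\times\mathbb R$.

Consider the time-averaged varifolds weighted by $\tilde\beta=(2\beta-1)_+\le\beta$. Their weights tend to $\mu$ and their first variations tend to zero, so they also converge to $V$. The same holds with weight $\beta$, since the mass of $\beta-\tilde\beta$ tends locally to zero.

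The $\tilde\beta$-weighted varifolds satisfy Hutchinson's integration by parts identity for the second fundamental form [Hu], up to an error bounded by $C\langle\int|\nabla\tilde\beta|\rangle\to0$. So the weak limit of $A$ is the generalized second fundamental form of $V$. On $\operatorname{reg}V$ this is the classical one. Weak lower semicontinuity in (3.4), together with Fatou's lemma for the term containing $\kappa_\alpha$, gives (c). Under the hypothesis of (d), we can arrange $|A|\le K+\delta$ on $\operatorname{spt}\tilde\beta$. This gives (d) on $\operatorname{reg}V$.

**Step 4: there are no classical singularities.** Suppose $V$ has one. By the Hopf lemma, its sheets have distinct tangent half-planes. So two of the sheets, $S_1$ and $S_2$, have non-parallel normals $\nu_1,\nu_2$ at the singular point.

Fix a small $\kappa>0$. Choose a small coordinate neighbourhood $B^2_\rho\times B^n_\rho$ in which the edge is tangent to $\{0\}\times\mathbb R^n$ at the origin. Take $\rho$ so small that the normal of each sheet varies by less than $\kappa/2$.

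For $l=1,2$, the area of $F_i\cap\{\kappa<|\nu-\nu_l|<2\kappa\}$ tends to zero. By (3.5) and Cauchy–Schwarz, so does the integral of $|\nabla\nu|$ over this set. The coarea formula gives $\kappa_i\in(\kappa,2\kappa)$ such that the disjoint sets
$$F_i^l=F_i\cap\{|\nu-\nu_l|<\kappa_i\}$$
have boundary measure tending to zero. Pass to a subsequence, and replace $\nu_l$ by $-\nu_l$ if necessary. Then $F^l_i$ converges as an integral current to a cycle with nonzero multiplicity along $S_l$.

Slice by the discs $B^2_\rho\times\{w\}$. For almost every $w$, along a subsequence, the disc misses $\partial F^l_i$ and the slices converge. For large $i$, the slice of $F^l_i$ therefore contains an arc that passes near the centre, has no endpoint inside the disc, and is everywhere nearly perpendicular to $\nu_l$. For small $\kappa$, the arcs for $l=1$ and $l=2$ must intersect. This contradicts embeddedness.

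**Step 5: regularity.** By (a) and (c), $\int q\eta^2\le\int|\nabla\eta|^2+C\int\eta^2$ on $\operatorname{reg}V$. Testing with product functions gives the same inequality on $\operatorname{reg}V_0$, with a larger $C$.

Choose $a$ so small that the first Dirichlet eigenvalue of $(-a,a)$ exceeds this $C$. Then $V_0\times(-a,a)$ has stable regular part. Its dimension is at most $7$, so its singular set is discrete by Wickramasekera's theorem. The singular set is also invariant in $y$. Hence it is empty.

**Step 6: proof of (b).** Take $\chi=(1+e^{\ell/4})^{-1}$ in (3.2). We have $\chi\le C|\chi'|$ where $\ell\ge0$. Where $\ell\le0$, (A1) bounds $|A|$. So on bounded time intervals,
$$\iint\omega^2\big(\chi|A|^2+|\nabla\chi|^2/\chi\big)\le C.$$
Let $z$ be a local signed distance to $S$, and let $\eta$ be a cutoff supported in its domain. By (a), $\iint\chi\eta^2z^2\to0$. Since $|\Delta z|\le C+|H|$, Cauchy–Schwarz gives
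$$\iint\chi\eta^2|\nabla z|^2=-\iint z\big(\chi\eta^2\Delta z+\nabla(\chi\eta^2)\cdot\nabla z\big)\to0.\tag{3.6}$$

Suppose (b) fails. Choose a smooth compactly supported function $0\le h\le1$ on the Grassmann bundle that vanishes near the tangent planes of $S$ and equals $1$ near a limit of the tangent planes at $p_i$. Put
$$v=(h-ce^{b_0t}\varphi_i)_+,$$
with $c>0$ so small that $v(p_i,\tau_i)\ge\frac12$ along a subsequence.

On bounded time intervals, $\varphi_i$ is bounded on $\operatorname{spt}v$, and so is $|A|$ by (A1). Since $|\Box h|\le C(1+|A|^2)$ and $\Box(e^{b_0t}\varphi_i)\ge0$, we get $\Box v\le C$ weakly. By (a) and (3.6), $\iint v\to0$. The weighted monotonicity formula gives, for small $r$,
$$v(p_i,\tau_i)\le Cr^2+Cr^{-n-3}\int_{\tau_i-r^2}^{\tau_i-r^2/2}\!\int v .$$
Letting $i\to\infty$ and then $r\to0$ gives a contradiction. ∎

## 4. The limit is stable

Let $\Sigma\subset N$ be a connected closed embedded hypersurface. Put $\tilde\Sigma=\Sigma$ if $\Sigma$ is two-sided, and let $\tilde\Sigma$ be its two-sided double cover otherwise. We pull the metric back to $\tilde\Sigma\times(-\delta,\delta)$ by the normal exponential map.

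**Lemma 4.1.** *If $\Sigma$ is minimal and stable, a neighbourhood of $\tilde\Sigma$ is foliated by graphs $\Sigma_\tau$ with $\Sigma_0=\tilde\Sigma$. Every minimal graph of small $C^3$ norm is a leaf.*

*Proof.* Let $f>0$ be the first eigenfunction of the Jacobi operator. The second eigenvalue is positive, so the operator is invertible on $f^\perp$. By the implicit function theorem, for small $\tau$ there is a unique small $v_\tau\in\tau f+f^\perp$ whose graph has mean curvature in $\mathbb Rf$. We have $\partial_\tau v_\tau=f>0$ at $\tau=0$, so these graphs foliate. Uniqueness gives the last assertion. ∎

Let $\mathcal M(K')$ be the set of connected closed embedded minimal hypersurfaces of $N$ with area at most $2\Lambda$ and $|A|\le K'$. It is compact in the Hausdorff metric. Convergence in it is smooth, possibly as a double cover. So the first eigenvalue of $-\Delta-q$ on functions is continuous on $\mathcal M(K')$.

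**Lemma 4.2.** *Every unstable $\Sigma_*\in\mathcal M(K')$ lies in an open and closed subset $\mathcal U\subset\mathcal M(K')$ with no stable member.*

*Proof.* The stable members form a closed set. In a compact metric space, a connected component is the intersection of its open and closed neighbourhoods. So it suffices to show that the component $\mathcal C$ of $\Sigma_*$ has no stable member.

Suppose $\Sigma\in\mathcal C$ is stable. By Lemma 4.1, the parameter $\tau$ embeds a neighbourhood of $\Sigma$ in $\mathcal M(K')$ into $\mathbb R$. (Use $|\tau|$ if $\Sigma$ is one-sided.) Since $\mathcal C$ is a continuum with more than one point, each of its points lies in arbitrarily small subcontinua with more than one point. So each member of $\mathcal C$ near $\Sigma$ belongs to a nontrivial interval of minimal leaves. Differentiating in $\tau$ gives a positive Jacobi field, so that member is stable.

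Thus the stable members are open and closed in $\mathcal C$. This contradicts $\Sigma_*\in\mathcal C$. ∎

**Proposition 4.3.** *If $\lambda_i=1$ in Proposition 3.1, every component of $\Sigma$ is stable.*

*Proof.* The idea is that, near an unstable limit, $\varphi$ must have been smaller at an earlier time.

Suppose a component $\Sigma_*$ is unstable. Choose $K'\ge K$ with $\Sigma_*\in\mathcal M(K')$, and take $\mathcal U$ from Lemma 4.2. For $\Sigma'\in\mathcal U$, let $f$ be the first eigenfunction, normalized by $\max f=1$. By compactness there are $L,c>0$ and a cutoff $0\le\rho\le1$ supported in $[-L,L]$ such that $\eta=f\rho(y)$ satisfies
$$\int_{\Sigma'\times\mathbb R}(q\eta^2-|\nabla\eta|^2)\ge c\qquad\text{for all }\Sigma'\in\mathcal U.$$
Put $c_1=c/(2\kappa_1)$ and $c_2=c_1/(4L\Lambda)$. There is $\gamma>0$ with the following property:

(∗) If $\Sigma'\in\mathcal U$, $\Sigma''\in\mathcal M(K')$, and a fraction at least $c_2$ of the area of $\Sigma''$ lies within distance $\gamma$ of $\Sigma'$, then $\Sigma''\in\mathcal U$.

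Otherwise, letting $\gamma\to0$ would give a member of $\mathcal U$ and a member of its complement that meet in positive measure. This contradicts unique continuation.

Call $(t,\alpha)$ *bad for $i$* if, for some $\Sigma'\in\mathcal U$,
$$\operatorname{Area}\big(M^i_t\cap\{\varphi_i\le\alpha\}\cap(B_\gamma(\Sigma')\times[-L,L])\big)\ge c_1.$$
Extend $\eta$ from $\Sigma_*\times\mathbb R$ to a function with values in $[0,1]$ that is supported in $B_\gamma(\Sigma_*)\times[-L,L]$ and vanishes on the other components of $S$. By (c), for each $\alpha\in(0,1]$ some $(t,\alpha)$ is bad for infinitely many $i$.

Let $\alpha_i$ be the infimum of those $\alpha$ for which $(t,\alpha)$ is bad for $i$ at some time $t$ of the $i$-th flow. Then $\alpha_i>0$, because $\varphi_i$ has a positive minimum on that compact flow. Along a subsequence, $\alpha_i\to0$.

Choose a time at which $2\alpha_i$ is bad, and let $t_i'$ be the corresponding original time. Since $Q_i\ge1$, we have $W\ge1/(2\alpha_i)$ somewhere at time $t_i'$. So $t_i'\to\infty$ by Lemma 2.1(1).

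Stop the flows at $t_i'$ and put $\varphi_i'=\varphi_i/\alpha_i$. Then
$$|A|\le K_i+\alpha_i\varphi_i',\qquad|H|+\nu_y\le(C_0+1)\alpha_i\varphi_i'.$$
So this new sequence is admissible, with the same $K$. Let $\mu'$ be its limit measure. By (d), the components of its limit belong to $\mathcal M(K')$. By (a), there is $\Sigma'\in\mathcal U$ with
$$\mu'\big(\overline{B_\gamma(\Sigma')}\times[-L,L]\big)\ge c_1,\qquad\text{while}\qquad\mu'(N\times[-L,L])\le4L\Lambda.$$
By (∗), some component of the new limit lies in $\mathcal U$.

Apply (c) to that component with $\alpha=\frac12$. For infinitely many $i$, this gives a time at which $\alpha_i/2$ is bad for $i$. That contradicts the definition of $\alpha_i$. ∎

Let $\mathcal S$ be the set of connected closed embedded stable minimal hypersurfaces of $N$ with area at most $2\Lambda$. By the Schoen–Simon estimate, $\mathcal S$ is compact, and its members have uniform bounds on curvature and all its derivatives.

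## 5. Proof of Theorem B

We first record two inequalities that hold where $|H|\le|A|/2$.

Let $k_1$ be the principal curvature of largest modulus, and put $k'=(|A|^2-k_1^2)^{1/2}$. Then
$$|A|\le|k_1|+k'\le|H|+(1+\sqrt n)k'.$$
So there is $c=c(n)>0$ with
$$|A|^2-|Ae|^2\ge c|A|^2\qquad\text{for every unit tangent vector }e.\tag{5.1}$$

Next write $\nabla A=v\otimes A+E$ with $v=\nabla\log|A|$. Then $|E|^2=|\nabla A|^2-|\nabla|A||^2$. By the Codazzi equation, the tensor $v_iA_{jk}-v_jA_{ik}$ has norm at most $2|E|+C$. By (5.1), its squared norm is at least $2c|\nabla|A||^2$. Insert this in the evolution equation of $|A|$. Where also $|A|$ is bounded below by a positive constant, we get
$$\Box|A|\le|A|^3-c'\frac{|\nabla|A||^2}{|A|}+C|A|.\tag{5.2}$$
Here $c'=c'(n)>0$. The constant $C$ depends on that lower bound and on the ambient curvature, and $C=0$ in Euclidean space.

**Lemma 5.1.** *In Proposition 3.1, suppose $|H|\le o(1)\varphi_i$. Let $p_i\in M^i_0$ converge to $p$, with $\varphi_i(p_i,0)$ bounded. Let $z$ be the signed distance to $S$ near $p$, and let $\Theta=|D^2z|+|D^3z|^{1/2}+|\mathrm{Rm}|^{1/2}$ at $p$. Then*
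$$\limsup_i|A|(p_i,0)\le C_n\Theta,$$
*where $C_n$ depends only on $n$.*

*Proof.* Suppose $|A|(p_i,0)\ge2a$ along a subsequence, where $2a>C_n\Theta$ and $C_n$ is large. We work in a small neighbourhood $U$ of $p$. There $S=\{z=0\}$, and the quantity defining $\Theta$ is less than $\Theta'=2a/C_n$. In the rescaled case, use the signed distances to hypersurfaces that converge smoothly to $S\cap U$.

*The tilt function.* Put $\sigma=\langle\nu,Dz\rangle$ and $g=(1+i^{-2}-\sigma^2)^{1/2}\le2$. We have
$$\Box\sigma=|A|^2\sigma+O(\Theta'|A|+\Theta'^2),\qquad|\nabla\sigma|\le g(|Ae|+\Theta'),$$
where $e$ is a unit vector parallel to $\nabla z$. The second estimate uses $D^2z(\cdot,Dz)=0$. A direct computation gives
$$g\,\Box g=-\sigma\Box\sigma+(1+i^{-2})|\nabla\sigma|^2/g^2.$$
Therefore, by (5.1), wherever $|H|\le|A|/2$ and $|A|\ge a/2$,
$$\Box g\le|A|^2g-\frac{c|A|^2}{2g},\qquad|\nabla g|\le C|A|.\tag{5.3}$$
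This is the only place where $C_n$ must be large.

*A maximum point.* Choose a cutoff $0\le\eta\le1$ that is compactly supported in $U\times(-1,0]$ and equals $1$ near $(p,0)$. Put $B_0=K+a+1$. Choose a smooth function $B$ on spacetime with $a\le B\le B_0$, such that $B=a$ near $(p,0)$ and $B=B_0$ wherever $\eta<1$. Set
$$m=8B_0/c,\qquad w=|A|+mg-B.$$
Let $Z_i$ be the maximum of $\eta^2w/\varphi_i$ on the flow, attained at $Y_i$. Evaluating at $p_i$ shows that $Z_i$ is bounded below by a positive constant. So at $Y_i$ we have $w>0$ and $\varphi_i\le C(|A|+1)$.

After passing to a subsequence, there are two cases. In the first, $|A|(Y_i)\to\infty$. In the second, $|A|(Y_i)$ is bounded. Then $\varphi_i(Y_i)$ is bounded, so $g(Y_i)\to0$ by (b), and $w>0$ gives $|A|(Y_i)\ge a-o(1)$. In both cases, at $Y_i$ and for large $i$,
$$|A|\ge a/2,\qquad|H|\le|A|/2,\qquad w\le C|A|,\qquad|A|/g\to\infty.\tag{5.4}$$

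We also claim that $\eta(Y_i)$ is bounded away from zero. If $\eta(Y_i)<1$, then (A1) gives $w\le\varphi_i+mg-1$ at $Y_i$. Along indices with $\varphi_i(Y_i)\le1$, (b) gives $g(Y_i)\to0$, so $w\le\varphi_i$. Along the other indices, $w\le(1+2m)\varphi_i$. Since $\eta^2=Z_i\varphi_i/w$ at $Y_i$, the claim follows.

*The contradiction.* The function $\eta^2w-Z_i\varphi_i$ has maximum $0$ at $Y_i$. So at $Y_i$,
$$0\le\eta^2(\Box w-qw)+w\,\Box\eta^2-4\eta\nabla\eta\cdot\nabla w.$$
By (5.2), (5.3) and the choice of $m$,
$$\Box w-qw\le-c'\frac{|\nabla|A||^2}{|A|}-\frac{cm|A|^2}{4g}+C|A|.$$
The two terms containing derivatives of $\eta$ sum to at most $c'\eta^2|\nabla|A||^2/|A|+C|A|$. Hence $\eta^2|A|/g\le C$ at $Y_i$. This contradicts (5.4). ∎

*Proof of Theorem B.* Choose $K$ larger than the supremum of $C_n\Theta$ over all points of all $\Sigma\times\mathbb R$ with $\Sigma\in\mathcal S$. We show that $|A|\le K+Q\varphi$ for some $Q$.

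If not, there are $Q_i\to\infty$, parameters $\varepsilon_i$, and first times $t_i$ at which $|A|=K+Q_i\varphi$ at some point $p_i$. By Lemma 2.1(1), $t_i\to\infty$. Translate vertically so that $p_i\in N\times\{0\}$. After passing to a subsequence, one of the following cases holds.

*Case 1: $|A|(p_i)$ is bounded.* Take $\lambda_i=1$. Since $|H|+\nu_y\le(C_0+1)\varphi_i/Q_i$, the sequence is admissible. By Proposition 4.3, the components of its limit belong to $\mathcal S$. Lemma 5.1 then contradicts $|A|(p_i)\ge K$.

*Case 2: $\lambda_i=|A|(p_i)\to\infty$.* Rescale by $\lambda_i$ about $p_i$. Then
$$|A|\le K/\lambda_i+\varphi_i,\qquad|H|\le C_0\varphi_i/Q_i,\qquad\nu_y=d_i\varphi_i,$$
where $d_i=\varepsilon_i\lambda_i/Q_i$. At $p_i$ we have $|A|=1$ and $\varphi_i\to1$. So we may assume $d_i\to d\in[0,1]$.

Suppose $d=0$. Then the sequence is admissible, with limiting constant $0$ in (A1). Letting $\alpha\to0$ in (c) shows that $\Sigma\times\mathbb R$ is stable, and hence so is $\Sigma\subset\mathbb R^{n+1}$. Since $\Sigma$ has Euclidean area growth, it is flat. Lemma 5.1 with $\Theta=0$ contradicts $|A|(p_i)=1$.

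Suppose $d>0$. Then $\varphi_i\le1/d_i$, so the curvatures are uniformly bounded. The sheets through $p_i$ subconverge smoothly to a minimal hypersurface in $\mathbb R^{n+2}$. On it $|A|\le\nu_y/d$, with equality at the origin, where $|A|=1$. Near the origin, (5.2) gives
$$(\Delta+|A|^2)(|A|-\nu_y/d)\ge c'|\nabla|A||^2/|A|.$$
By the strong maximum principle, $|A|=\nu_y/d$ near the origin, and then both sides are constant there. This contradicts $\Delta\nu_y+|A|^2\nu_y=0$. ∎

## 6. Smoothness along a sequence of times

From now on, write $M^s_t=\{u(\cdot,t)=s\}$.

### The exceptional levels

By Lemma 2.1(2), the pigeonhole principle and a diagonal argument, there are $\varepsilon_k\to0$ and times $t_j>j+1$, with $t_{j+1}>t_j+2$, such that
$$\lim_{j\to\infty}\limsup_{k\to\infty}\int_{t_j-j}^{t_j}\int_NH^2W=0 .$$
After passing to subsequences, the following limit of push-forward measures on $\mathbb R$ exists and is finite:
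$$\mathfrak m=\lim_{j\to\infty}\lim_{k\to\infty}\ u^{\varepsilon_k}(\cdot,t_j)_\#\big((1+|H|)\,d\mathrm{vol}_N\big).$$

Let $E$ consist of the atoms of $\mathfrak m$ and the local extreme values of $u$ on $N\times(0,\infty)$. Each local extreme value is the maximum or minimum of $u$ on a member of a countable base. So $E$ is countable.

**Fix $s\notin E$.** The function $u-s$ takes both signs near every point of $\{u=s,\ t>0\}$. Hence, for $t>0$, the spacetime tracks of $\Gamma^{\varepsilon_k,s}$ converge as sets to $\{u=s\}\times\mathbb R$.

Pass to a subsequence so that the measures $H^2\,d\mathcal H^{n+1}dt$ on these tracks converge to a measure $\mathfrak d$. For a cutoff $\rho(y)$ we have
$$\frac d{dt}\int\rho^2\le-\frac12\int\rho^2H^2+2\int|D\rho|^2.$$
With Lemma 2.1(3), this gives
$$\mathfrak d(N\times[-L,L]\times[0,T])\le C(L+T/L)\qquad\text{for }L\ge1.\tag{6.1}$$
Divide by $L$ and let $L\to\infty$. It follows that
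$$\sum_j\inf_y\mathfrak d\big(N\times[y-2,y+2]\times[t_j-1,t_j+1]\big)<\infty.$$
Choose $y_j$ such that the measure of the corresponding set tends to zero.

We can now choose integers $k_0(j)$ with the following property. Take any sequence $k(j)\ge k_0(j)$, and write
$$\varepsilon=\varepsilon_{k(j)},\qquad u_j=u^{\varepsilon}(\cdot,t_j),\qquad s_j=s+\varepsilon y_j,\qquad\Gamma^j=\Gamma^{\varepsilon,s_j}.$$
Then, as $j\to\infty$,
$$\varepsilon\to0,\qquad s_j\to s,\qquad\sup|u_j-u(\cdot,t_j)|\to0,\qquad(u_j)_\#\big((1+|H|)d\mathrm{vol}_N\big)\to\mathfrak m,\tag{6.2}$$
$$\int_{t_j-j}^{t_j}\int_NH^2W\to0,\qquad\int_{t_j-1}^{t_j+1}\int_{\Gamma^j_t\cap\{|y|<2\}}H^2\to0.\tag{6.3}$$

For the next two lemmas, fix such a sequence $k(j)$ and points $p_j\to p$ in $N$ with $u_j(p_j)\to s$. We pass to subsequences freely.

### Separating the sheets

**Lemma 6.1.** *There are $\Sigma\in\mathcal S$ through $p$, smooth functions $v_j$ with $\sup|v_j-u_j|\to0$, and positive numbers $\gamma_j\to0$ with the following property. In Fermi coordinates $(x,z)$ about $\Sigma$, on a fixed neighbourhood of $p$,*
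$$|D_xv_j|\le(C|z|+\gamma_j)|\partial_zv_j|+\gamma_j.\tag{6.4}$$

*Proof.* Put $I_j(\sigma)=\int_{t_j-j}^{t_j}\int_{\Gamma^{\varepsilon,\sigma}_t}e^{-|y|}H^2$. By Fubini's theorem and (6.3),
$$\int_{\mathbb R}I_j(\sigma)\,d\sigma=2\int_{t_j-j}^{t_j}\int_NH^2W\to0.$$
So there are open sets $G_j\subset\mathbb R$ with $|\mathbb R\setminus G_j|\to0$ and $\sup_{G_j}I_j\to0$. Choose smooth functions $\psi_j$ with $0\le\psi_j'\le1$, with $\psi_j'=0$ off $G_j$, and with $\psi_j\to\mathrm{id}$ locally uniformly. Set $v_j=\psi_j\circ u_j$.

We may assume that, for each integer $l\ge1$, the sets
$$\{(x,Du_j(x)^\perp):\ u_j(x)\in G_j,\ |Du_j(x)|\ge1/l\}$$
converge in the Hausdorff sense to a subset $\mathcal T_l$ of the Grassmann bundle of $N$, possibly empty. Let $\mathcal T$ be the closure of $\bigcup_l\mathcal T_l$.

The point $p$ lies in the projection of $\mathcal T$. Otherwise $Dv_j\to0$ uniformly on a ball about $p$. Then $u_j\to s$ on that ball, and $s$ would be an atom of $\mathfrak m$.

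Take $(p',P')\in\mathcal T_l$, approximated by points on levels $\sigma_j\in G_j$. By Theorem B, the flows $\Gamma^{\varepsilon,\sigma_j}$ stopped at $t_j$ form an admissible sequence, with $Q_j$ a fixed constant. By Propositions 3.1(b) and 4.3, a subsequential limit has a component $\Sigma'\in\mathcal S$ through $p'$.

Now take any $(p'',P'')\in\mathcal T_{l'}$. Along this subsequence, add the graphs through its approximating points, if they are different graphs. The union is still admissible. Its limit contains $\Sigma'$ and a component $\Sigma''\in\mathcal S$ tangent to $P''$ at $p''$. The limit is embedded, so $\Sigma'$ and $\Sigma''$ are equal or disjoint.

Members of $\mathcal S$ have uniformly bounded geometry. The difference of two disjoint minimal graphs satisfies a linear elliptic equation. By the Harnack inequality and the interior gradient estimate, its gradient is bounded by a constant times its value.

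Consequently the following holds in Fermi coordinates of a fixed size about a geodesic ball of $\Sigma'$ centred at $p'$: every $(p'',P'')\in\mathcal T$ makes an angle at most $C|z(p'')|$ with the level sets of $z$. The constants are uniform. By compactness of $\mathcal S$, we can let $p'\to p$. This gives the same statement for some $\Sigma\in\mathcal S$ through $p$.

Finally, at points where $|Dv_j|\ge1/l$, the plane $Dv_j^\perp$ is within $o(1)$ of $\mathcal T_l$. Letting $l\to\infty$ slowly gives (6.4). ∎

**Lemma 6.2.** *Fix a sufficiently small $R>0$, then $\delta\in(0,R/10)$, and then a sufficiently small $r>0$. For large $j$, there are continuous functions $f^-_j<f_j^+$ on $\overline B_R$ such that the region*
$$D_j=\{(x,z):\ |x|<R,\ f^-_j(x)<z<f^+_j(x)\}$$
*contains $p_j$ and satisfies:*

1. *$D_j\subset\{|z|\le3\delta\}\cap\{|u_j-s|<2r\}$.*
2. *On each of the graphs of $f_j^\pm$, the function $u_j-s$ tends uniformly to one of the constants $r$, $-r$.*
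3. *If these two constants differ, there is a $C\delta$-Lipschitz function $f_j$ with $f^-_j\le f_j\le f^+_j$.*

*Proof.* Lift each straight segment in $\overline B_R$, with unit direction $e$, by solving
$$\dot z=-\frac{\partial_ev_j\,\partial_zv_j}{(\partial_zv_j)^2+\gamma_j}.$$
Along a lift, $\dot v_j=\gamma_j\partial_ev_j/((\partial_zv_j)^2+\gamma_j)$. By (6.4),
$$|\dot z|\le C|z|+o(1),\qquad|\dot v_j|=o(1).$$
So $u_j$ changes by $o(1)$ along every lift. Take $R$ so small that $e^{2CR}\le2$.

Lifting radial segments from $(0,h)$, $|h|\le\delta$, gives graphs $z=Z_j(x,h)$. They are continuous in $(x,h)$ and strictly increasing in $h$. The point $p_j$ lies on the graph with some parameter $h_j\to0$.

Let $(a_j,b_j)$ be the component containing $h_j$ of
$$\{h\in(-\delta,\delta):\ |u_j(0,h)-s|<r\}.$$
Put $f^-_j=Z_j(\cdot,a_j)$ and $f^+_j=Z_j(\cdot,b_j)$. Then (1) holds.

If $b_j=\delta$, then $D_j$ contains $B_R\times(\delta/8,\delta/4)$. For small $r$ this is impossible, because
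$$\limsup_j\operatorname{vol}D_j\le\mathfrak m([s-2r,s+2r])$$
and $s$ is not an atom of $\mathfrak m$. Similarly $a_j\ne-\delta$. This proves (2).

For (3), put
$$f_j(x)=\max_{x'\in\overline B_R}\big(f^-_j(x')-C'\delta|x-x'|\big),$$
where $C'\delta$ bounds the slopes of all lifts that start in $\{|z|\le3\delta\}$. Lift the segment from $x'$ to $x$, starting on the lower graph. Since $u_j$ changes by $o(1)$, this lift cannot meet the upper graph. Hence $f_j<f_j^+$. Clearly $f_j\ge f_j^-$. ∎

### Curvature bounds

**Lemma 6.3.** *For each $m$ there is $C_m$ such that, for all large $j$ and all $k\ge k_0(j)$,*
$$|\nabla^mA|\le C_m\quad\text{on }\Gamma^{\varepsilon_k,s}_t\cap\{|y-y_j|\le1\},\qquad|t-t_j|\le1/j.$$

*Proof.* Suppose not. After a vertical translation, there are $k(j)$ and points $(p_j,y_j')\in\Gamma^j_{t_j'}$ at which $|\nabla^mA|\to\infty$. Here $t_j'-t_j\to0$ and $(p_j,y_j')\to(p,y_*)$, with $|y_*|\le1$. Since $|\partial_tu^\varepsilon|\le C_0$, we have $u_j(p_j)\to s$. So Lemmas 6.1 and 6.2 apply.

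Consider the pieces
$$P_{j,t}=\Gamma^j_t\cap(D_j\times(-2,2)),\qquad|t-t_j|\le\min\{1,r/(2C_0)\}.$$
By Lemma 6.2(2) and the bound on $\partial_tu^\varepsilon$, they do not reach the top or bottom of $D_j$. So they form a smooth flow without boundary in the coordinate cylinder $B_R\times(-R,R)\times(-2,2)$. By (6.3), the spacetime integral of $H^2$ tends to zero. Hence, along a subsequence, the slices at all these times converge to one stationary integral varifold $V$.

We bound the density of $V$ by calibration at time $t_j$. The field $\xi=Du_j/W$ satisfies $|\xi|\le1$ and $\operatorname{div}\xi=H$.

Let $\sigma=s_j+\varepsilon y$, with $|y|<2$, be a regular value of $u_j$. Let $\chi_\sigma$ be the indicator function of $\{u_j>\sigma\}$ in $D_j$. It is constant near the top of $D_j$ and constant near the bottom. Extend it above and below $D_j$ by these constants.

Define a comparison function $\chi$ as follows. If the two constants agree, $\chi$ is that constant. Otherwise $\chi$ takes the two constants above and below the graph of $f_j$, respectively. In either case, $\chi=\chi_\sigma$ outside $D_j$.

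Fix a small $\kappa>0$. Let $0\le\zeta(x,y)\le1$ be a cutoff supported in the $(n+1)$-ball of radius $R$ about $(0,y_*)$, and equal to $1$ on the concentric ball of radius $(1-\kappa)R$. For fixed $y$,
$$\int_{D_j\cap\{u_j=\sigma\}}\zeta\frac{|Du_j|}W=\int\zeta\xi\cdot D\chi_\sigma=\int\zeta\xi\cdot D\chi-\int(\chi_\sigma-\chi)\operatorname{div}(\zeta\xi).$$
For small $R$, Lemma 6.2(3) bounds the first term on the right by $(1+\kappa)\int\zeta\,dx$. Integrate in $y$ and use (2.1). This gives
$$\int_{P_{j,t_j}}\zeta\le(1+\kappa)\int\zeta\,dx\,dy+C(\zeta)\int_{D_j}(1+|H|).$$
The upper limit of the last integral is at most $\mathfrak m([s-2r,s+2r])$. We choose $r$ after $R$ and $\zeta$, so this term is as small as we wish.

Thus $V$ has mass at most $(1+2\kappa)|B^{n+1}_R|$ in the ambient ball of radius $(1-2\kappa)R$ about $(p,y_*)$. By the monotonicity formula, for small $R$ its density at $(p,y_*)$ is at most $1+C\kappa$.

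For a static flow, this density equals the Gaussian density. For small $\kappa$, White's theorem therefore bounds $|\nabla^mA|$ at the chosen points. This is a contradiction. ∎

**Proposition 6.4.** *For large $j$, $M^s_{t_j}$ is a smooth closed embedded hypersurface, possibly empty. Along a subsequence, the number of components is constant, and each component converges smoothly, as an immersion, to a covering of a member of $\mathcal S$.*

*Proof.* Fix a large $j$ and let $k\to\infty$ in Lemma 6.3. Locally in spacetime, the flows are unions of boundedly many ordered graphs, and these subconverge smoothly. Two limit graphs that touch at time $t_j$ coincide at that time, by the strong maximum principle.

The limit set is $\{u=s\}\times\mathbb R$. So $M^s_{t_j}$ is smooth and embedded. Its area is at most $\Lambda$, and each derivative of its curvature is bounded as $j\to\infty$. Hence its components subconverge as immersions.

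Let $p_j\in M^s_{t_j}$ converge to $p$. Apply Lemmas 6.1 and 6.2. By (6.2), the sheet of $M^s_{t_j}$ through $p_j$ misses the graphs of $f^\pm_j$. So, in the coordinate cylinder, it lies in $\{|z|\le3\delta\}$. Since $\delta$ is arbitrary, the limit sheet lies in $\Sigma\in\mathcal S$. By unique continuation, each connected limit immersion covers a single member of $\mathcal S$. ∎

## 7. Proof of Theorem A

**Reduction.** It suffices to treat a compact subinterval $I'\subset I$. Extend the leaf parameter from $\Phi(M\times I')$ to a Morse function $u_0$ on $N$. Each leaf is open and closed in a level set of $u_0$, and the same remains true of its flow. So it is enough to prove the conclusions for $M^s_t=\{u(\cdot,t)=s\}$ with $s\notin E$. We may assume that this flow never becomes empty.

**Finite dissipation.** Let $J$ be the open set of times near which $M^s_t$ is a classical flow. For $t\in J$, the function $u-s$ changes sign across $M^s_t$, because $s$ is not a local extreme value. In particular, $M^s_t$ is two-sided.

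Take a limit Brakke flow of the $\Gamma^{\varepsilon_k,s}$. For $t\in J$ it is supported on $M^s_t\times\mathbb R$. By the sign change, its multiplicity there is at least one. Testing the first variation with normal fields shows that, for almost every such $t$, the normal part of its mean curvature is the classical mean curvature.

By lower semicontinuity, $\mathfrak d\ge H^2d\mathcal H^{n+1}dt$ on these slices. Dividing (6.1) by $L$ and letting $L\to\infty$ gives
$$\int_J\int_{M^s_t}H^2<\infty.\tag{7.1}$$

**Trapping.** Work along the subsequence of Proposition 6.4. A component converging to $\Sigma\in\mathcal S$ lifts to an embedded multigraph over $\tilde\Sigma$, and hence to a union of graphs. Choose one of these graphs for each component. Their $C^\infty$ norms tend to zero.

We claim the following. For every small $\delta>0$ and all large $j$, the classical flow from $M^s_{t_j}$ exists forever, and the chosen graphs keep $C^3$ norm less than $\delta$.

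The classical flow continues as long as these norms stay below $\delta$. So if the claim fails, then for infinitely many $j$ there is a first time $t_j'$ at which one of the norms equals $\delta$. We may assume that this graph always lies over the same $\tilde\Sigma$. By continuous dependence on initial data, $t_j'-t_j\to\infty$.

Consider this graph at any times $t_j''\in[t_j+1,t_j']$. By parabolic estimates and (7.1), it subconverges smoothly to a minimal graph. By Lemma 4.1, that graph is a leaf $\Sigma_\tau$.

At the times $t_j'$, the limit has norm $\delta$. So it is a leaf $\Sigma_b$ with $b\ne0$, say $b>0$. Let $t_j''$ be the first time at which the maximum of $\tau$ on the graph equals $b/2$. Again $t_j''-t_j\to\infty$. The limit at these times is a minimal leaf on which $\max\tau=b/2$. Thus $\Sigma_{b/2}$ is minimal.

But the graph is disjoint from $\Sigma_{b/2}$ at time $t_j$ and touches it at time $t_j''$. This contradicts the avoidance principle, and the claim follows.

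**Conclusion.** The claim shows that $M^s_t$ is a classical flow for all large $t$, which is (1). Since $\delta$ is arbitrary, each component converges in $C^3$ to a single member $\Sigma$ of $\mathcal S$ as $t\to\infty$. Parabolic estimates make the convergence smooth.

If $\Sigma$ is two-sided, the component is a single graph over $\Sigma$. Suppose $\Sigma$ is one-sided. The chosen graph over $\tilde\Sigma$ cannot be invariant under the deck transformation, because the component is two-sided. So the graph projects injectively to $N$, and the component covers $\Sigma$ twice. This proves (2). ∎
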